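\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Zhat}{\widehat{Z}}
\newcommand{\lr}[1]{(\!(#1)\!)}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Cbar}{\overline{C}}
\newcommand{\qbinom}{\genfrac{[}{]}{0pt}{}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}

\title[The GM surgery formula is not an invariant]{The Gukov--Manolescu surgery formula is not a topological invariant}
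\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the Dehn surgery conjecture of Gukov and Manolescu (GM), which expresses the $q$-series $\Zhat$ of a closed 3-manifold through the GM series of a knot. We construct infinitely many pairs of fibered knots with the same $(-1)$-surgery for which the GM formula converges and gives different series. Hence no 3-manifold invariant satisfies the formula. We show that the same pairs rule out the formula based on the residues of the inverted Habiro series, as well as every linear formula whose kernel has comparable growth.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The GM series and the surgery conjecture}
Gukov, Pei, Putrov and Vafa predicted a $q$-series invariant $\Zhat(Y)$ of closed 3-manifolds and gave a formula for it when $Y$ is a negative-definite plumbing \cite{GPPV}. To reach other manifolds, Gukov and Manolescu \cite{GM} proposed to attach to a knot $K\subset S^3$ a series\footnote{As in \cite{Sv}, we keep one half of the series of \cite{GM} and divide it by $x^{1/2}$. The overall sign plays no role.}
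\[
F_K(x,q)=\sum_k f_k(q)\,x^k
\]
which resums the Melvin--Morton--Rozansky expansion of the colored Jones polynomials. It is known to exist, with $f_k\in\Z[q^{\pm1}]$, for homogeneous braid knots \cite{Park21} and for fibered knots with at most 12 crossings \cite{OSSS}.

The \emph{surgery conjecture} \cite[Conj.~1.7]{GM} says that $\Zhat$ of a Dehn surgery on $K$ is a Laplace transform of $F_K$ whenever this transform is defined. For the slope $-1$ the manifold is an integral homology sphere, and the conjecture reads
\begin{equation}\label{eq:GM}
\Zhat(S^3_{-1}(K))\doteq Z(K)\coloneqq\sum_k q^{k^2}(f_k-f_{k-1}).
\end{equation}
Here $\doteq$ denotes equality up to a factor $\pm q^d$ with $d\in\Q$.

There is no general definition of the left-hand side. In practice the surgery formula serves as the definition, and it gave the first values of $\Zhat$ for hyperbolic manifolds \cite{GM}. The basic question is therefore whether $Z(K)$ depends only on the manifold. We show that it does not.

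\begin{theorem}\label{thm:main}
For integers $p,r\geq40$, put $g=pr$ and let $K_{p,r}$ be the knot of Definition~\ref{def:knot}.
\begin{enumerate}
\item There is an orientation-preserving homeomorphism $S^3_{-1}(K_{p,r})\cong S^3_{-1}(K_{r,p})$.
\item The knot $K_{p,r}$ is fibered of genus $g$, and it has a GM series with coefficients in $\Z[q^{\pm1}]$.
\item The sum \eqref{eq:GM} converges, both in $\Z\lr q$ and for $0<|q|<1$, and
\[
Z(K_{p,r})=q^{g^2-3g+1}\left(1-2q^{2g-1}-q^{2g-1+r(r-1)}+O(q^{4g-3})\right).
\]
\end{enumerate}
In particular, $Z(K_{p,r})$ is not a monomial multiple of $Z(K_{r,p})$ if $p\neq r$. The surgery conjecture is false for every possible definition of $\Zhat$.
\end{theorem}

Let us comment on the scope of the theorem:
\begin{itemize}
\item The two knots have the same genus and are surgered along the same slope, and the manifold has a single $\mathrm{spin}^c$ structure. The discrepancy cannot be absorbed into a normalization or a labeling.
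\item The theorem does not exclude an invariant $\Zhat$ defined by other means. It shows that such an invariant cannot be computed by \eqref{eq:GM} from the series with Laurent polynomial coefficients used in \cite{GM,Park21,OSSS,Sv}.
\end{itemize}

\subsection{Other surgery formulas}
One may hope to repair the conjecture by changing the formula. Park proposed a regularized formula based on the inverted Habiro series \cite{Park21}, and Svoboda related it to the GM formula through the residues of that series \cite{Sv}. Our knots satisfy the lower bound condition of \cite{Sv}, and the residue formula also takes different values on them (Proposition~\ref{prop:residues}). Changing the kernel $q^{k^2}-q^{(k+1)^2}$ of \eqref{eq:GM} does not help either:

\begin{theorem}\label{thm:kernel}
Let $c_k\in\C\lr q$ be nonzero series whose minimal exponents satisfy $\delta(c_{k+1})\geq\delta(c_k)+k$ for all large $k$. For $r\geq40$ and all large $p$, the sum $\sum_kc_kf_k$ converges for $K_{p,r}$ and for $K_{r,p}$, and the two values are different.
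\end{theorem}

We also observe that \eqref{eq:GM} disagrees with the plumbing formula of \cite{GPPV} for the connected sum of two trefoils (Proposition~\ref{prop:granny}). Taken alone, that example could be blamed on the plumbing formula. Theorem~\ref{thm:main} makes no use of it.

\subsection{Braids and periodic orbits}
Links with two unknotted components are a classical source of knots with a common surgery \cite{Lickorish,Brakes}. Our links are built from exchangeable braids in the sense of Morton \cite{Morton}, in such a way that both resulting knots are fibered.

To compute $F_K$, we write it as a sum of traces of Lawrence representations. A formula of this kind for the Melvin--Morton--Rozansky expansion is due to Ito \cite{Ito}. We prove the version that we need using a method of Rozansky \cite{Roz}. The traces are Lefschetz numbers, so they count collections of periodic orbits weighted by linking numbers. This point of view appears in the work of Jiang--Zheng \cite{JZ} and Martel \cite{Martel}, and in Park's count of flow loops \cite{Park26}. For our braids, the linking numbers of all orbits can be bounded by hand, and just two orbits contribute to the second coefficient of $F_K$.

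Passaro and San Mart\'in Su\'arez found that a \emph{link} can have several GM series, conjecturally one for each fibered face \cite{PS}. Together with \cite{Park26} and Theorem~\ref{thm:main}, this suggests that $Z(K)$ should be regarded as an invariant of a 3-manifold equipped with a flow. We do not prove such a statement here.

\subsection{Plan of the paper}
Section 2 fixes conventions. In Section 3, we express the GM series through fixed points on configuration spaces. In Section 4, we define the knots $K_{p,r}$ and identify their surgeries. In Section 5, we bound the degrees of their coefficients and compute the first two. The consequences for surgery formulas are drawn in Section 6.

\section{Preliminaries}

\subsection{\texorpdfstring{$q$}{q}-analogs and valuation}
We write $(a;q)_n=\prod_{j=0}^{n-1}(1-aq^j)$, $(q)_n=(q;q)_n$ and $[n]=(q^{n/2}-q^{-n/2})/(q^{1/2}-q^{-1/2})$. The binomial coefficient formed from the numbers $[n]$ is $\qbinom nk$. The minimal exponent of $q$ in a Laurent series $f$ is denoted by $\delta(f)$. Angles are measured in full turns.

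\subsection{The GM series}
Let $J_{K,N}(q)$ be the colored Jones polynomial in the conventions of \cite{GM}. Thus it is $1$ for the unknot, and $J_{K,2}=q^{-1}+q^{-3}-q^{-4}$ for the right-handed trefoil. By \cite{Roz}, there is a series
\[
R_K(x,\hbar)=\sum_{j\geq0}\frac{P_j(x)}{\Delta_K(x)^{2j+1}}\hbar^j,\qquad P_j\in\Q[x+x^{-1}],\quad P_0=1,
\]
such that $J_{K,N}(e^\hbar)=R_K(e^{N\hbar},\hbar)$ in $\Q[N][[\hbar]]$. Here $\Delta_K$ is the Alexander polynomial.

\begin{definition}
A series $F_K\in\Z[q^{\pm1}]\lr x$ is the \emph{GM series} of $K$ if $F_K(x,e^\hbar)$ is the expansion of $(x^{-1}-1)R_K(x,\hbar)$ at $x=0$.
\end{definition}

A Laurent polynomial is determined by its expansion at $q=1$. Hence $F_K$ is unique if it exists, and it agrees with the series of \cite{Park21,OSSS} whenever these are defined. The GM series of the mirror image $\Kbar$ is $F_K(x,q^{-1})$.

\subsection{Verma modules}
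Let $V$ be the free $\Z[t^{\pm1},q^{\pm1}]$-module with basis $v_0,v_1,\dots$, where $v_i$ has degree $i$. The braid group $B_\ell$ acts on $V^{\otimes\ell}$, a positive crossing acting by
\begin{equation}\label{eq:R}
v_i\otimes v_j\longmapsto\sum_{k=0}^i\frac{(q)_i}{(q)_k(q)_{i-k}}\,t^kq^{jk}\,(tq^j;q)_{i-k}\;v_{i+j-k}\otimes v_k.
\end{equation}
The inverse is obtained by exchanging the two factors and inverting $t$ and $q$. Up to a rescaling, this is the braiding of the Verma module of $U_q(\mathfrak{sl}_2)$; see \cite{Roz,Park20}. For $b\in B_\ell$, let $\tau_n$ be the trace of $b$ in degree $n$, with $\tau_{-1}=0$, and put
\[
\lambda_n(t,q)=\tau_n-\tau_{n-1}.
\]
For generic $t$ and $q$, this is the trace of $b$ on the highest weight vectors of degree $n$.

For $t=q^{1-N}$, the vectors $v_0,\dots,v_{N-1}$ span the $N$-dimensional module $V_N$. Let $\tau_n^N$ be the trace of $b$ on the degree $n$ part of $V_N^{\otimes\ell}$. If $b$ has exponent sum $w$ and closes to a knot $K$, then
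\begin{equation}\label{eq:jones}
[N]\,J_{K,N}=t^{w/2}\sum_n\tau^N_n\,q^{\ell(N-1)/2-n},\qquad \tau_n^N=\tau^N_{\ell(N-1)-n}.
\end{equation}
The second equality holds because $b$ commutes with the quantum group.

\section{Traces of braids}

In this section, we express the GM series through the traces $\lambda_n$, and the traces through periodic orbits.

\subsection{Trace formula}

\begin{proposition}[cf.\ \cite{Ito}]\label{prop:trace}
Let $b\in B_\ell$, $\ell\geq2$, have exponent sum $w$ and close to a knot $K$. If $\lambda_n\to0$ in the $t$-adic topology, then the GM series of $K$ exists and
\begin{equation}\label{eq:trace}
F_K(x,q)=q\,t^{(w-\ell-1)/2}\sum_{n\geq0}\lambda_n(t,q)\,(q^{-n}-t^\ell q^{n-1}),\qquad t=qx.
\end{equation}
\end{proposition}

\begin{proof}
Put $q=e^\hbar$ and $\Lambda(Y)=\sum_n\lambda_nY^n$. We first show that the coefficients of $\Lambda$ in $\hbar$ are rational functions, following \cite{Roz}. Taking logarithms, we see that the coefficient in \eqref{eq:R} is $\binom ik(1-t)^{i-k}t^k$ times an element of $\Q(t)[i,j,k][[\hbar]]$. The first factor is the value of $\binom ik\alpha^{i-k}\beta^k\gamma^j$ at $(\alpha,\beta,\gamma)=(1-t,t,1)$. The latter is a matrix entry of the substitution $X_1\mapsto\alpha X_1+\beta X_2$, $X_2\mapsto\gamma X_1$ in the basis of monomials. Multiplication by a polynomial in $i,j,k$ is realized by a polynomial in $\alpha\partial_\alpha$, $\beta\partial_\beta$, $\gamma\partial_\gamma$. Negative crossings are treated in the same way.

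Give each crossing its own parameters $\alpha,\beta,\gamma$. The graded trace of the resulting linear substitution $B$ is $1/\det(1-YB)$. After specializing the parameters, $B$ becomes the unreduced Burau matrix of $b$. Since $b$ closes to a knot,
\[
\det(1-YB)=(1-Y)\,Q(t,Y),\qquad Q(1,Y)=1+Y+\dots+Y^{\ell-1}.
\]
So each coefficient of $\Lambda$ in $\hbar$ has the form $A/((1-Y)Q)^m$ with $A\in\Q(t)[Y]$. This coefficient lies in $\Q[t^{\pm1}][[Y]]$, hence $A\in\Q[t^{\pm1},Y]$. By assumption it also lies in $\Q[Y]\lr t$, hence $(1-Y)^m$ divides $A$. Therefore
\begin{equation}\label{eq:rational}
\Lambda\in\Q[t^{\pm1},Y,Q^{-1}][[\hbar]].
\end{equation}
We may thus substitute $Y=q^{\pm1}$ and define
\[
S(t,\hbar)=q^{1/2}t^{(w-\ell)/2}\left(\Lambda(q^{-1})-q^{-1}t^\ell\Lambda(q)\right).
\]
The right-hand side of \eqref{eq:trace} is the expansion of $x^{-1/2}S(qx,\hbar)$ at $x=0$. Since $R_K$ is invariant under $x\mapsto x^{-1}$, it remains to prove that
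\begin{equation}\label{eq:goal}
S(q^{1-N},\hbar)=(q^{N/2}-q^{-N/2})J_{K,N}\quad\text{in }\Q[N][[\hbar]].
\end{equation}

Set $t=q^{1-N}$ and $M=\ell(N-1)+1$. The trace $\tau_n$ is a sum over labelings of the edges of the closed braid. By \eqref{eq:R}, in a labeling of nonzero weight, a strand that enters a crossing with a label less than $N$ also leaves with such a label. If $n<\ell N$, then some label is less than $N$, and so all of them are, because $K$ is connected. Hence $\tau_n=\tau_n^N$ for $n\leq M$. Put $\gamma_n=\lambda_n(q^{M/2-n}-q^{n-M/2})$. Then \eqref{eq:jones} gives
\begin{equation}\label{eq:finite}
\gamma_{M-n}=\gamma_n\quad(0\leq n\leq M),\qquad (q^{N/2}-q^{-N/2})J_{K,N}=t^{w/2}\sum_{0\leq n<M/2}\gamma_n.
\end{equation}

Now work modulo a fixed power of $\hbar$. Let $\mathcal Q$ be the space of sequences $\sum_\zeta\zeta^n\pi_\zeta(n)$, where $\zeta\neq1$ runs over the $\ell$-th roots of unity and the $\pi_\zeta$ are polynomials. By \eqref{eq:rational}, there is $\tilde\gamma\in\mathcal Q$ with $\gamma_n=\tilde\gamma(n)$ for $n\geq n_0$. Both $n_0$ and the degrees of the $\pi_\zeta$ are bounded independently of $N$. Moreover, $t^{-w/2}S$ is the Abel sum of $\sum_{n\geq0}\gamma_n$.

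Take $N$ large and odd. Then \eqref{eq:finite} forces $\tilde\gamma(M-n)=\tilde\gamma(n)$ for all $n\in\Z$. The Abel sum $\Gamma(n)$ of $\sum_{i\geq n}\tilde\gamma(i)$ is the unique element of $\mathcal Q$ with $\Gamma(n)-\Gamma(n+1)=\tilde\gamma(n)$. By uniqueness, $\Gamma(M+1-n)=-\Gamma(n)$, so $\Gamma$ vanishes at the integer $(M+1)/2$. The Abel sum of $\sum_{n\geq0}\gamma_n$ is therefore the finite sum in \eqref{eq:finite}. Thus each coefficient of \eqref{eq:goal} is correct for all large odd $N$. It is a polynomial in $N$, so \eqref{eq:goal} follows.
\end{proof}

\begin{remark}\label{rem:trefoil}
For the generator $\sigma_1\in B_2$, we have $\lambda_n=(-t)^nq^{\binom n2}$. For $\sigma_1^3$, the formula gives
\[
x^{1/2}F_{3_1^r}=\sum_{m>0}\chi(m)\,q^{(m^2+23)/24}x^{m/2},\qquad \chi(m)=\genfrac(){}{}{12}{m},
\]
in agreement with \cite[Thm.~1.3]{GM}.
\end{remark}

\subsection{Fixed points}
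Let $P\subset\C$ be a set of $\ell$ points. Let $\varphi=(\varphi_s)_{0\leq s\leq1}$ be a smooth isotopy of $\C$ with $\varphi_0=\mathrm{id}$ and $\varphi_1(P)=P$, which consists of rotations about $0$ outside a compact set. The motion of $P$ is a braid $b$, with counterclockwise half twists counted as positive. We use the same letter for an isotopy and its time-one map.

For $z\neq z'$, let $\theta_\varphi(z,z')$ be the angle through which $\varphi_s(z)-\varphi_s(z')$ turns, and put
\[
\mu_\varphi(z)=\sum_{y\in P}\theta_\varphi(z,y).
\]
Both functions are additive under concatenation of isotopies.

Let $C_n$ be the space of $n$-element subsets of $S^2\setminus(P\cup\{\infty\})$. Let $\Cbar_n$ be its Axelrod--Singer compactification \cite{Sinha}, in which the points may collide with each other, with $P$ and with $\infty$. It is a compact manifold with corners, its interior is $C_n$, and $\varphi$ acts on it. The directions of $z_i-z_j$ and $z_i-y$ extend continuously to the compactification, and hence so do $\theta_\varphi$ and $\mu_\varphi$. Every fixed point $\{z_1,\dots,z_n\}\in\Cbar_n$ determines two integers
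\begin{equation}\label{eq:mh}
m=\sum_i\mu_\varphi(z_i),\qquad h=\sum_{i\neq j}\theta_\varphi(z_i,z_j).
\end{equation}
For a fixed point in $C_n$, the orbits of the $z_i$ form a closed $n$-braid. Its linking number with the closure of $b$ is $m$, and its exponent sum is $h$. Let $\ind(n,m,h)$ be the total index of the fixed points in $\Cbar_n$ with given $m$ and $h$.

\begin{lemma}[cf.\ \cite{JZ,Martel,Park26}]\label{lem:lefschetz}
We have
\[
\lambda_n(t,q)=(-1)^n\sum_{m,h}\ind(n,m,h)\,t^m(-q)^h.
\]
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the rank one local system on $C_n$ with monodromy $t$ when a point circles an element of $P$, and $-q$ when two points are exchanged by a half twist. By Kohno's theorem \cite{Kohno} (see also \cite{Ito}), for generic $t$ and $q$ the homology $H_*(C_n;\mathcal L)$ is concentrated in degree $n$. There it is isomorphic, as a representation of $B_\ell$, to the space of highest weight vectors of degree $n$ in $V^{\otimes\ell}$.

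So $(-1)^n\lambda_n$ is the Lefschetz number of $\varphi$ on $\Cbar_n$ with coefficients in $\mathcal L$. By the generalized Lefschetz theorem \cite{Husseini}, this number is the sum of the indices of the fixed point classes, each multiplied by the monodromy along its orbit. That monodromy is $t^m(-q)^h$.
\end{proof}

\section{The knots \texorpdfstring{$K_{p,r}$}{K(p,r)}}

In this section, we define the knots and prove Theorem~\ref{thm:main}(1). We only assume $p,r\geq2$. We put $g=pr$, $\zeta=e^{2\pi\iu/g}$ and $\eps=1/(4r)$.

\subsection{Definition}\label{sec:def}
Let $D_1$ and $D_2$ be the closed discs of radius $2$ centered at $-3$ and $3$. For $i\in\Z/r$, let $B_i\subset D_1$ be the closed disc of radius $2\eps$ centered at $-3+\zeta^{pi}$. The discs $B_i$ are disjoint. For each of these $r+2$ discs $D$, we denote its center by $o_D$, and we call the concentric disc with $3/4$ of its radius the \emph{core}. The set
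\[
P=\{-3+\zeta^{pj}+\eps\zeta^{(p+1)j}\}_{j\in\Z/g}\cup\{3-\zeta^j\}_{j\in\Z/g}
\]
has $p$ points in the core of each $B_i$ and $g$ points in the core of $D_2$. The set $P$ and the family of discs are invariant under complex conjugation.

For each disc $D$, choose a smooth function $\rho_D(z)$ which is a nondecreasing function of $|z-o_D|$, vanishes outside $D$, and on the core takes the constant value
\[
\rho_{D_1}=-2+\tfrac1r,\qquad\rho_{D_2}=-2+\tfrac1g,\qquad\rho_{B_i}=-1+\tfrac1g.
\]
We use the same profile for all $B_i$. Let $T^D_s(z)=o_D+e^{2\pi\iu s\rho_D(z)}(z-o_D)$, and define the isotopy $G$ by
\[
G_s=e^{2\pi\iu s}\cdot\Big(T_s^{D_1}\circ T_s^{D_2}\circ\prod_iT_s^{B_i}\Big).
\]
Its time-one map permutes the $B_i$ cyclically and acts on each half of $P$ by $j\mapsto j+1$.

The real segment $e=[-2+\eps,2]$ joins two points of $P$. Let $E$ be a closed solid ellipse which has the same axes of symmetry as $e$, contains $e$ in its interior, and lies in a small neighborhood of $e$. Let $\sigma$ be the counterclockwise half twist about $e$ supported in $E$. Precisely, $\sigma$ is affinely conjugate to an isotopy of a round disc that rotates each concentric circle by an angle in $[0,\frac12]$. Let $\varphi$ be the isotopy $\sigma$ followed by $G$. It permutes $P$ cyclically.

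\begin{definition}\label{def:knot}
The knot $\Kbar_{p,r}$ is the closure of the $2g$-strand braid traced by $P$ under $\varphi$. The knot $K_{p,r}$ is its mirror image.
\end{definition}

\subsection{A surgery description}
Write $S^3=(\C\times S^1)\cup A$ with coordinates $(z,w)$. The axis $A$ is the circle $|z|=\infty$, oriented by $\arg z$. Consider the closed $g$-braids
\[
\Gamma_{p,r}=\{(\xi^p+\eps\xi^{p+1-g},\,\xi^g):|\xi|=1\},\qquad\Gamma_g=\{(\xi,\xi^g):|\xi|=1\}
\]
in the solid torus $\{|z|\leq2\}$. The \emph{spoke} of either braid is the real ray in the page $w=1$ that runs outwards from the point $\xi=1$. Along $\Gamma_{p,r}$, we have
\begin{equation}\label{eq:monotone}
\frac{d\arg z}{d\arg\xi}\geq p-\frac{g\eps}{1-\eps}>0.
\end{equation}

By a \emph{rung} of an oriented two-component link, we mean an arc joining the components, together with a nowhere zero normal field that equals the oriented tangent vector at both ends. A small ball around a rung can be identified, preserving orientation, with a standard ball around a flat letter H whose uprights both point upwards. This identification is unique up to isotopy once we decide which component is on the left. The two choices differ by the half turn $\iota$ about the vertical axis.

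The spoke of $\Gamma_{p,r}$ is a rung $\alpha$ of $\Gamma_{p,r}\cup A$. We give it a normal field along which both $\arg z$ and $\arg w$ increase at interior points. This is possible by \eqref{eq:monotone}.

\begin{lemma}\label{lem:link}
There is a rational tangle $T$, depending only on $g$, with the following property. Let $L_{p,r}$ be obtained from $\Gamma_{p,r}\cup A$ by inserting $T$ into the ball around $\alpha$, with $\Gamma_{p,r}$ on the left. Then $L_{p,r}$ has two components, and $(+1,+1)$-surgery on it gives $S^3_{+1}(\Kbar_{p,r})$.
\end{lemma}

\begin{proof}
Under $G$, the discs $D_1$ and $D_2$ sweep out tubes around the components $H_1$, $H_2$ of the positive Hopf link. For $0\leq s\leq g$ and $\xi=e^{2\pi\iu s/g}$, the endpoints of $e$ follow the paths
\[
-3e^{2\pi\iu s}+e^{-2\pi\iu s}(\xi^p+\eps\xi^{p+1-g}),\qquad 3e^{2\pi\iu s}-e^{-2\pi\iu s}\xi
\]
under the iterated isotopy. So the closed braid of $G$ is the satellite of $H_1\cup H_2$ with patterns $\Gamma_{p,r}$ and $\Gamma_g$ and framings $-1$.

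The half twist $\sigma$ joins the two components by a band along $e$. Inside the tubes, $e$ runs along the two spokes, and there we may take the band to be transverse to the meridian discs. Outside the first tube, the resulting picture depends only on $g$.

The exterior of the tubes is a product $T^2\times I$. The remaining part $[-1,1]$ of $e$ is isotopic to a vertical arc, since it is a cocore of the essential annulus swept out by $e^{2\pi\iu s}[-1,1]$. Hence it is also a cocore of the Seifert annulus of $H_1\cup H_2$. This annulus is unknotted and induces the framing $-1$. It is therefore obtained by $(+1)$-surgery on $A$ from an untwisted annulus bounded by the circle $z=0$ and a small meridian of $A$.

It follows that $(+1)$-surgery on $A$ produces $\Kbar_{p,r}$ from the following knot $L$. Take $\Gamma_{p,r}$ in its standard position. Place a copy of $\Gamma_g$ with framing $0$ along a small, oppositely oriented meridian of $A$. Join the two by a band along $\alpha$. The linking number of $L$ with $A$ is $g-g=0$, so the surgery on $A$ does not change the framing of $L$. Thus $(+1,+1)$-surgery on $L_{p,r}=L\cup A$ gives $S^3_{+1}(\Kbar_{p,r})$.

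The links $L\cup A$ and $\Gamma_{p,r}\cup A$ differ only in a ball around $\alpha$, where the first is a tangle $T$ depending only on $g$. The copy of $\Gamma_g$ lies on a torus encircling $A$, and the band is attached to it on the outer side. Slide all $g$ turns to the inner side of the torus. Then $T$ consists of an arc of $A$ and a second arc which coils $g$ times around it and whose two ends are twisted together. This is a rational tangle.
\end{proof}

\subsection{Symmetry}

\begin{lemma}\label{lem:exchange}
There is an orientation-preserving diffeomorphism of $S^3$ which takes $\Gamma_{p,r}$ to $A$, takes $A$ to $\Gamma_{r,p}$, and takes the rung to the rung.
\end{lemma}

\begin{proof}
On the complement of the circle $z=0$, we use the coordinates $\eta=z/|z|\in S^1$ and $\kappa=w\eta^{-r}/|z|\in\C$. The axis is $\{\kappa=0\}$. On $\Gamma_{p,r}$, with $\nu=\eps\xi^{1-g}$, we have
\[
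\kappa=\frac{|1+\nu|^{r-1}}{(1+\nu)^r},\qquad\eta=\xi^p\,\frac{1+\nu}{|1+\nu|}.
\]
As $\nu$ traverses the circle of radius $\eps$, the point $\kappa$ traverses a small simple closed curve around $1$ in the same sense. By \eqref{eq:monotone}, $\Gamma_{p,r}$ is transverse to the discs $\eta=\mathrm{const}$. After an isotopy preserving these discs, we may thus assume that
\[
\Gamma_{p,r}=\{\kappa=1-\eps\xi^{1-g},\ \eta=\xi^p\},\qquad\alpha=\{0\leq\kappa\leq1-\eps,\ \eta=1\}.
\]
A further isotopy preserving the discs acts on a large solid torus by $\kappa\mapsto1-\kappa$. In the coordinates $(z,w)$, it moves $\Gamma_{p,r}$, $A$ and $\alpha$ to
\begin{equation}\label{eq:model}
\{(\eps^{-1}\xi^p,\xi)\},\qquad\{(\xi,\xi^r)\},\qquad[1,\eps^{-1}]\times\{1\}.
\end{equation}

The normal field of $\alpha$ stays positively transverse to the discs $\eta=\mathrm{const}$, and this property determines it up to homotopy. So in \eqref{eq:model} we may again assume that both $\arg z$ and $\arg w$ increase along it. The map
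\[
(|z|,\arg z,\arg w)\longmapsto(\eps^{-1}|z|^{-1},\arg w,\arg z)
\]
preserves the orientation of $S^3$ and this rung. It takes \eqref{eq:model} to the same model with $p$ and $r$ exchanged, and with the two components exchanged. The value of $\eps<1$ in \eqref{eq:model} is immaterial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
The diffeomorphism of Lemma~\ref{lem:exchange} takes $L_{p,r}$ to the link obtained from $\Gamma_{r,p}\cup A$ by inserting $\iota(T)$. The half turn $\iota$ fixes none of the four endpoints of the tangle. Hence it preserves the isotopy class of every essential simple closed curve in the four-punctured sphere. A rational tangle is determined by such a curve, so $\iota(T)$ is isotopic to $T$ relative to the boundary. Thus $L_{p,r}$ and $L_{r,p}$ are equivalent as unoriented, unordered links. Lemma~\ref{lem:link} gives $S^3_{+1}(\Kbar_{p,r})\cong S^3_{+1}(\Kbar_{r,p})$, and we take mirror images.
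\end{proof}

\section{The GM series of \texorpdfstring{$K_{p,r}$}{K(p,r)}}

In this section, we apply Lemma~\ref{lem:lefschetz} to the isotopy $\varphi$ of Section~\ref{sec:def}. The winding numbers of $G$ are explicit. The half twist changes them only slightly, because an orbit links the braid many times between two visits to $E$.

\subsection{Winding numbers}
Define
\[
\omega(z,z')=1+\sum_D\max(\rho_D(z),\rho_D(z')),
\]
\[
u(z)=\sum_{y\in P}\omega(z,y)=2g+g\rho_{D_1}(z)+g\rho_{D_2}(z)+p\sum_i\rho_{B_i}(z).
\]
These functions are continuous on $S^2\times S^2$ and $S^2$, and they are invariant under $G$. We have
\begin{equation}\label{eq:u}
u\geq\tfrac1r\ \text{ on each }B_i,\qquad u\geq1\ \text{ on }D_2,\qquad u\geq p\ \text{ elsewhere}.
\end{equation}
In the first two cases, equality holds on the core.

\begin{lemma}\label{lem:winding}
If $E$ is close enough to $e$, the following statements hold for all $j\geq1$.
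\begin{enumerate}
\item[(a)] $|\theta_{G^j}(z,z')-j\omega(z,z')|\leq\frac12$.
\item[(b)] $|\theta_\sigma|\leq1$ and $|\mu_\sigma|\leq\frac52$. If $z,z'\notin E$, then $\theta_\sigma(z,z')=\mu_\sigma(z)=0$.
\item[(c)] If $z$ and $G^jz$ lie in $E$, then $|\mu_{G^j}(z)-ju(z)|\leq\frac12$ and $ju(z)\geq p-1$.
\item[(d)] If $G^jz=z$ and $z$ is not the center of $D_2$ or of some $B_i$, then $ju(z)\geq p$.
\end{enumerate}
They also hold for the limit points that occur in the compactification.
\end{lemma}

\begin{proof}
(a) Let $D$ be the smallest disc containing $z$ and $z'$, where we count $\C$ as a disc equal to its own core. We define points $\hat z,\hat z'$ as follows. If both $z$ and $z'$ lie in the core of $D$, we replace each of them by the center of the largest disc that contains it and is properly contained in $D$, if there is one. Otherwise, we replace the point closer to $o_D$ (or $z'$, in case of a tie) by $o_D$, and keep the other.

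The vector $G_s\hat z-G_s\hat z'$ rotates with constant speed $\omega(z,z')$. At all times it makes an acute angle with $G_sz-G_sz'$. Indeed, the two vectors are nonzero, and their difference is no longer than the first. Let $\psi(z,z')\in(-\frac14,\frac14)$ be the angle from $\hat z-\hat z'$ to $z-z'$. Then
\begin{equation}\label{eq:psi}
\theta_{G^j}(z,z')-j\omega(z,z')=\psi(G^jz,G^jz')-\psi(z,z'),
\end{equation}
which proves (a).

(b) For the half twist of a round disc, the same argument gives $-\frac12\leq\theta\leq1$. An affine conjugation preserves $|\theta|\leq1$, since its action on directions commutes with $v\mapsto-v$. Clearly $\theta_\sigma(z,z')=0$ for $z,z'\notin E$. If $z\notin E$, the contributions of the two endpoints of $e$ to $\mu_\sigma(z)$ cancel, because $E$ is convex. If $z\in E$, they are together at most $2$ in absolute value. The polynomial $\prod_{y\in P\setminus e}(z-y)$ is real and nonzero on $e$. For $E$ close to $e$, its argument varies by at most $\frac12$ on $E$. This bounds the remaining contributions.

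(c) Put $\Psi(z)=\sum_{y\in P}\psi(z,y)$. By \eqref{eq:psi},
\[
\mu_{G^j}(z)-ju(z)=\Psi(G^jz)-\Psi(z).
\]
The boundaries of the discs and their cores cut the plane into finitely many regions, and $\Psi$ is uniformly continuous on each of them. The regions that meet $e$ are invariant under complex conjugation, and $\Psi(\bar z)=-\Psi(z)$. Hence $|\Psi|\leq\frac14$ on an open neighborhood of $e$. Choosing $E$ inside this neighborhood gives the first inequality.

For the second, by \eqref{eq:u} we may assume that $z\in D_2$ or $z\in B_i$. If $z\in D_2$, then $G^j$ turns $z$ about the center through the angle
\[
j(1+\rho_{D_2}(z))\equiv ju(z)/g\pmod1.
\]
If $z$ and $G^jz$ both lie in $B_i$, then $r$ divides $j$, and the angle about the center of $B_i$ is
\[
j(-1+\tfrac1r+\rho_{B_i}(z))\equiv ju(z)/p\pmod1.
\]
In both cases the number on the right is at least $1/g$, by \eqref{eq:u}. For $E$ close to $e$, it meets no $B_i$ other than $B_0$, and it contains no center. Moreover, $E\cap D_2$ and $E\cap B_0$ subtend angles less than $1/g$ at the centers of these discs. So the number on the right exceeds $1-1/g$, which gives $ju(z)\geq p-1$.

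(d) Again we may assume that $z$ lies in $D_2$ or in some $B_i$. Now the number on the right is a positive integer.

The estimates for $\theta$ and $\mu$ were proved on open sets, so they extend to limit points by continuity.
\end{proof}

\subsection{Bounds for fixed points}
From now on, we assume $p,r\geq40$. We have not tried to optimize this bound.

\begin{lemma}\label{lem:bounds}
For every fixed point of $\varphi$ in $\Cbar_n$, the integers \eqref{eq:mh} satisfy
\[
n\leq2rm,\qquad h-n\leq0.3\,m^2,\qquad h+n\leq0.3\,m^2+5m+2.
\]
There are exactly two fixed points with $m=1$. One is the center of $D_2$, with $(n,h)=(1,0)$. The other is the set of centers of the $B_i$, with $(n,h)=(r,-(r-1)^2)$. Both have index $1$.
\end{lemma}

\begin{proof}
Let $\varphi(z_i)=z_{\pi(i)}$ for a permutation $\pi$, and put $U=\sum_iu(z_i)$. Call an index $i$ \emph{marked} if $z_i\in E$, and let $k$ be the number of marked indices.

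A cycle of $\pi$ without marked indices is a periodic orbit of $G$. Applying Lemma~\ref{lem:winding}(a) to high iterates, we see that it contributes the same amount to $m$ and to $U$. The other cycles split into $k$ segments, each leading from a marked index $i$ to the next marked index $\pi^j(i)$. Such a segment contributes $\mu_\sigma(z_i)+\mu_{G^j}(\sigma z_i)$ to $m$, and $ju(\sigma z_i)$ to $U$. By (b) and (c),
\begin{equation}\label{eq:mU}
|m-U|\leq3k,\qquad39k\leq U,\qquad\text{and hence}\qquad U\leq\tfrac{13}{12}m.
\end{equation}
In particular, $n\leq rU\leq2rm$ by \eqref{eq:u}.

We argue in the same way for the action of $\pi$ on ordered pairs of distinct indices. At most $2kn$ pairs contain a marked index, and by (a) and (b) each segment causes an error of at most $\frac32$. Therefore
\begin{equation}\label{eq:homega}
\Big|h-\sum_{i\neq j}\omega(z_i,z_j)\Big|\leq3kn.
\end{equation}
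The definitions of $\omega$ and $u$ give
\[
\omega(z,z')\leq\begin{cases}
-1+\frac1r+\frac1g(u(z)+u(z'))&\text{if }z,z'\in D_1,\\
-1+\frac1g(u(z)+u(z'))&\text{if }z,z'\notin D_1,\\
1&\text{otherwise.}
\end{cases}
\]
Suppose that $n_1$ of the points $z_i$ lie in $D_1$ and $n_2$ lie outside, and put $d=n_1-n_2$. Summing over pairs, we obtain
\[
h-n\leq-d^2+\frac{n_1^2}r+\frac{2nU}g+3kn\leq-d^2+\frac{n_1^2}{40}+0.08\,nU.
\]
By \eqref{eq:u}, we have $n_2\leq U$. Hence $n_1\leq U+|d|$ and $n\leq2U+|d|$. This gives $n_1^2\leq2U^2+2d^2$ and $nU\leq\frac52U^2+\frac12d^2$, so
\[
h-n\leq0.25\,U^2-0.91\,d^2\leq0.3\,m^2-0.91\,d^2.
\]
This proves the second inequality. The third follows by adding $2n\leq5m+2|d|$.

If $m=1$, then \eqref{eq:mU} gives $k=0$ and $U=1$. By \eqref{eq:u} and Lemma~\ref{lem:winding}(d), only the two listed fixed points are possible, and \eqref{eq:homega} gives their values of $h$. Near them $\varphi$ is complex affine, and the return maps are rotations through $1/g$ and $1/p$. So both have index $1$.
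\end{proof}

\subsection{The coefficients}

\begin{proposition}\label{prop:coefs}
The GM series of $K_{p,r}$ exists. Its coefficients vanish for $k<g-1$, and
\[
f_{g-1}=q^{-g},\qquad f_g=-q^{-g}\big(1+q^{r(r-1)}\big),
\]
\[
\delta(f_{g-1+j})\geq-g-j-0.3\,j^2\quad\text{for all }j\geq0.
\]
The sum of the absolute values of the coefficients of $f_k$ grows at most exponentially in $k$.
\end{proposition}

\begin{proof}
The braid of $G$ has exponent sum $\sum_{y\neq y'}\omega(y,y')$, by Lemma~\ref{lem:winding}(a) applied to high iterates. For every $y\in P$, we have $u(y)-\omega(y,y)=2-\frac1g$. So the braid of $\varphi$ has $\ell=2g$ strands and exponent sum $4g-1$. By Lemmas~\ref{lem:lefschetz} and \ref{lem:bounds}, $\lambda_n$ contains only powers $t^m$ with $m\geq n/(2r)$. Proposition~\ref{prop:trace} applies and gives
\[
F_{\Kbar_{p,r}}=q\,t^{g-1}\sum_{n\geq0}\lambda_n\,(q^{-n}-t^{2g}q^{n-1})=q\,t^{g-1}\sum_{j\geq0}e_j(q)\,t^j,\qquad t=qx,
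\]
with $e_j\in\Z[q^{\pm1}]$. Each monomial of $e_j$ is either $q^{h-n}$ with $m=j$, or $q^{h+n-1}$ with $m=j-2g$. In both cases its exponent is at most $0.3\,j^2$, by Lemma~\ref{lem:bounds}. The same lemma gives $e_0=1$ and
\[
e_1=-q^{-1}+(-1)^r(-q)^{-(r-1)^2}q^{-r}=-q^{-1}\big(1+q^{-r(r-1)}\big).
\]
For the mirror image $K_{p,r}$, we have $f_{g-1+j}=q^{-g-j}e_j(q^{-1})$, and the formulas follow.

The absolute values of the integer coefficients in \eqref{eq:R} sum to at most $3^i$. So the corresponding sum for $\lambda_n$ grows at most exponentially in $n$. Only the terms with $n\leq2rj$ contribute to $e_j$, which proves the last statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
It remains to prove fiberedness and to find the genus. The exterior $X$ of $\Kbar_{p,r}$ and its braid axis is the mapping torus of $\varphi$ on $\Cbar_1$. Let $\Omega$ be a closed 1-form on $X$ representing the linking number with $\Kbar_{p,r}$. Its integral over the orbit of $z$ up to time $j$ differs from $\mu_{\varphi^j}(z)$ by a bounded amount. Cut the orbit at its visits to $E$. Using Lemma~\ref{lem:winding}(a) for the first and last pieces, and (b) and (c) for the others, we get
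\[
\mu_{\varphi^j}(z)\geq\frac{12\,j}{13\,r}-C
\]
with $C$ independent of $z$ and $j$.

As in \cite{Schwartzman}, we average $\Omega$ along the flow for a long time. The result is a cohomologous closed form which is positive on the flow, also on $\partial X$. It defines a fibration $X\to S^1$. The fibers meet the torus around the axis in meridians, so the fibration extends over the axis. Hence the knot is fibered. Since $(x^{-1}-1)/\Delta_K=F_K(x,1)=x^{g-1}+\cdots$, its Alexander polynomial has breadth $2g$, and its genus is $g$.
\end{proof}

\section{Surgery formulas}

\subsection{GM surgery formula}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Both kinds of convergence follow from Proposition~\ref{prop:coefs}. Write $Z(K_{p,r})=\sum_k(q^{k^2}-q^{(k+1)^2})f_k$ and divide by $q^{(g-1)^2-g}$. The terms with $k=g-1$ and $k=g$ give
\[
(1-q^{2g-1})-(q^{2g-1}-q^{4g})\big(1+q^{r(r-1)}\big).
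\]
For $j\geq2$, the term with $k=g-1+j$ has valuation at least $0.7\,j^2+(2g-3)j>4g-4$. This proves the expansion.

Now let $p>r$, so that $r(r-1)<g$. After this normalization, both $Z(K_{p,r})$ and $Z(K_{r,p})$ start with $1$. The coefficient of $q^{2g-1+r(r-1)}$ is $-1$ in the first series and $0$ in the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
Take $p>r$ so large that the assumption on $c_k$ holds for $k\geq g$. By Proposition~\ref{prop:coefs}, the terms with $k<g$ are the same for the two knots. The terms with $k=g$ differ by $c_gq^{-g}(q^{p(p-1)}-q^{r(r-1)})$, which has valuation $\delta(c_g)-g+r(r-1)$. For $i\geq1$ and either knot,
\[
\delta(c_{g+i}f_{g+i})-\delta(c_g)+g\geq ig+\binom i2-(i+1)-0.3\,(i+1)^2.
\]
The right-hand side tends to infinity, and it is at least $g-4>r(r-1)$. So both sums converge, and their difference is nonzero.
\end{proof}

\subsection{Surgery using residues}
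We recall some formulas from \cite{Park21} and \cite[\S\S3--5]{Sv}. The inverted Habiro coefficients of $K$ are
\begin{equation}\label{eq:habiro}
a_{-k-1}=\sum_{i=0}^k(-1)^{k+i}\qbinom{2k}{k-i}\frac{[2i+1]}{[k+i+1]}f_i.
\end{equation}
The lower bound condition says that $\delta(a_{-k-1})+\binom k2$ is bounded below. Under this condition, the residue $\mathsf r_j$ of the inverted Habiro series at $x=q^j$ is a Laurent series, and $\delta(\mathsf r_j)-\binom{j+1}2$ is bounded below. Moreover, for $k\geq0$,
\begin{equation}\label{eq:fres}
f_k=-\mathsf r_0-\sum_{j\geq1}(q^{-j(k+1)}+q^{jk})\,\mathsf r_j.
\end{equation}
For the slope $-1$, the residue formula of \cite[\S7.2]{Sv} is
\[
Z^{\mathrm{res}}(K)=\sum_{j\geq1}\mathsf r_j\,(1-q^{-j})\sum_{n=0}^{j-1}q^{n^2-jn}.
\]

\begin{proposition}\label{prop:residues}
For $p,r\geq40$, the knot $K_{p,r}$ satisfies the lower bound condition, and $Z^{\mathrm{res}}(K_{p,r})=Z(K_{p,r})$. In particular, $Z^{\mathrm{res}}(K)$ is not an invariant of $S^3_{-1}(K)$.
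\end{proposition}

\begin{proof}
The coefficient of $f_i$ in \eqref{eq:habiro} has valuation $\binom i2-\binom k2$. By Proposition~\ref{prop:coefs}, $\delta(f_i)+\binom i2$ is bounded below. This gives the lower bound condition. Since $f_0=0$, \eqref{eq:fres} gives
\[
Z(K_{p,r})=\sum_{k\geq0}\sum_{j\geq1}\mathsf r_j\,(1-q^{-j})(q^{k^2-jk}-q^{k^2+jk}).
\]
Up to a constant, the valuation of the general term is at least $k^2-jk+\binom j2$, which tends to infinity. As in \cite{Sv}, we may therefore sum over $k$ first, and that sum telescopes.
\end{proof}

\subsection{Plumbed manifolds}
Let $M$ be the linking matrix of a negative-definite plumbing tree for a homology sphere $Y$. The formula of \cite{GPPV} is
\[
\Zhat(Y)\doteq\sum_{\vec l}c_{\vec l}\;q^{-\vec l^{\,T}M^{-1}\vec l/4}.
\]
Here $c_{\vec l}$ are the coefficients of $\prod_v(z_v-z_v^{-1})^{2-\deg v}$, where each factor is replaced by the average of its expansions at $0$ and $\infty$.

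\begin{proposition}\label{prop:granny}
For $K=3_1^r\#3_1^r$, we have
\[
Z(K)\doteq1-2q^9+\cdots,\qquad\Zhat(S^3_{-1}(K))\doteq\tfrac12(1-q+q^2+\cdots).
\]
\end{proposition}

\begin{proof}
Put $W(m,n)=(m^2+n^2)/24+(m+n)^2/4$. The colored Jones polynomials are multiplicative under connected sum, so $(1-x)F_K=(x^{1/2}F_{3_1^r})^2$. By Remark~\ref{rem:trefoil},
\[
Z(K)\doteq\sum_{m,n>0}\chi(m)\chi(n)\,q^{W(m,n)}.
\]

Consider the tree in which a vertex of weight $-13$ is joined to two vertices of weight $-1$, each carrying two leaves of weights $-2$ and $-3$. It is negative definite, and it blows down to $K$ with framing $-1$. Only vectors $\vec l$ of the following form contribute: the central entry is $0$, and on each branch the entries are an odd integer $k$ and two signs $\epsilon,\epsilon'$. Let $m$ and $n$ be the values of $6k+3\epsilon+2\epsilon'$ on the two branches. Then $c_{\vec l}=\frac14\sgn(mn)\chi(m)\chi(n)$, and $-\vec l^{\,T}M^{-1}\vec l/4=W(m,n)+\frac5{12}$. Thus
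\[
\Zhat(S^3_{-1}(K))\doteq\frac14\sum_{m,n\in\Z}\sgn(mn)\chi(m)\chi(n)\,q^{W(m,n)}.
\]
The statement follows by expanding the two sums.
\end{proof}

\begin{remark}
This does not contradict the surgery theorem for plumbed knots \cite[Thm.~1.2]{GM}. The knot series in that theorem is defined by a plumbing formula. Proposition~\ref{prop:granny} shows that this series need not be the Laurent polynomial resummation of $R_K$.
\end{remark}

\end{document}
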